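\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\D}{\partial}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Two-dimensional Loewner boundaries]{Hyperbolic groups with Loewner boundary of topological dimension $2$ and analytic dimension $1$}
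\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many quasi-isometry classes of hyperbolic groups whose boundaries are quasisymmetric to Loewner spaces, have topological dimension $2$, and are not manifolds. They come from gluing copies of a compact hyperbolic $3$-manifold along its totally geodesic boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Loewner space} is a compact Ahlfors $p$-regular metric space, $p>1$, that supports a $(1,p)$-Poincar\'e inequality. Much of the theory of quasiconformal maps holds in these spaces \cite{HK}, so a hyperbolic group whose boundary is quasisymmetric to one is open to rigidity arguments of Mostow type \cite{BP2,Kl}. To our knowledge, the groups known to have such a boundary are quasi-isometric to spaces of only two kinds:
\begin{enumerate}
\item Rank one symmetric spaces, whose boundaries are spheres.
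\item Fuchsian buildings, whose boundaries are Menger curves \cite{BP1}.
\end{enumerate}
The problem of finding others is raised in \cite[Secs.~1, 7]{BoK} and \cite[Sec.~1.1]{BK}. By \cite{BoK}, it amounts to finding boundaries whose Ahlfors regular conformal dimension exceeds $1$ and is attained. Attainment can fail \cite{BP3}. Bourdon--Kleiner \cite{BK} and Clais \cite{Cl} verified a combinatorial version of the Loewner property for certain Coxeter groups and higher dimensional buildings, but for general self-similar spaces that property does not imply attainment \cite{AEB}. The recent attainment results of \cite{AEBR} concern one-dimensional spaces of Laakso type.

Here we give a third family of examples. Let $H$ be the Coxeter group on $s_1,\ldots,s_4$ whose diagram is a path with labels $3,5,k$, let $T=\langle s_2,s_3,s_4\rangle$, and put
$$
G=G_{k,q}=H*_T\bigl(T\times\Z/(q+1)\bigr).
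$$
The \emph{analytic dimension} of a Loewner space is the rank of its Cheeger cotangent bundle \cite{Ch}.

\begin{theorem}\label{thm_main}
For every sufficiently large odd $k$ and every $q\geq q_0(k)$, the group $G$ is hyperbolic, and $\D G$ carries a metric $d$, quasisymmetric to the visual metrics, with the following properties.
\begin{enumerate}
\item $(\D G,d)$ is Ahlfors $p$-regular, and $p$ is its Ahlfors regular conformal dimension. Moreover $|p-\log_2k|$ is bounded by an absolute constant.
\item $(\D G,d)$ is a Loewner space (see Section \ref{sec_metric}).
\item $\D G$ has topological dimension $2$ and is not a manifold.
\item $(\D G,d)$ has analytic dimension $1$ (see Section \ref{sec_analytic}).
\end{enumerate}
\end{theorem}

By (3), $G$ is not quasi-isometric to a rank one symmetric space or to a Fuchsian building. By (1), we obtain infinitely many quasi-isometry classes. A torsion-free finite index subgroup of $H$ is the fundamental group of a compact hyperbolic $3$-manifold with totally geodesic boundary, and $G$ is virtually the fundamental group of $q+1$ copies of this manifold with their boundaries identified.

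The proof uses planar topology throughout, and the parity of $k$ at one point. This leaves two questions.

\begin{question}
Is there a hyperbolic group whose boundary is Loewner, has topological dimension at least $3$, and is not a sphere?
\end{question}

\begin{question}
Is $\D G_{k,q}$ quasisymmetric to a Loewner space when $k$ is even?
\end{question}

\subsection*{Organization of the paper}
Section \ref{sec_overview} describes $\D G$ and outlines the argument. Sections \ref{sec_unfold}--\ref{sec_cutoff} construct an invariant energy on the $2$-sphere, and Sections \ref{sec_potential}--\ref{sec_level} study one of its minimizers. Theorem \ref{thm_main} is deduced in Sections \ref{sec_metric} and \ref{sec_analytic}.

\section{Overview of the proof of Theorem \ref{thm_main}}\label{sec_overview}

{\bf Standing assumptions:} $k$ is a large odd integer and $q\geq2$. The notation of this section is used in all later sections.

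\subsection*{The weighted sphere}
The group $H$ is the symmetry group of the tiling of $\HH^3$ by regular icosahedra with dihedral angle $2\pi/k$. The vertices of the tiling are hyperideal. We identify each {\bf vertex} with the closed round disc in $S^2=\D\HH^3$ cut off by its polar plane. These discs are disjoint, and their stabilizers are the conjugates of $T$. The complement of their interiors is the limit set $\Lambda$ of $H$, a carpet of zero area, and $H$ acts cocompactly on its convex hull $\C$. A point lying in no vertex is {\bf buried}. By Moore's theorem, collapsing each vertex to a point gives a $2$-sphere $\hat S$.

A {\bf mirror} is the circle fixed by a reflection in $H$. As $3,5,k$ are odd, all reflections are conjugate, so the plane of each mirror is the perpendicular bisector of some edge. The stabilizer of the plane acts cocompactly on its intersection with $\C$. Hence
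\begin{equation}\label{eq_parity}
\begin{gathered}
\text{every point of $\Lambda$ on a mirror}\\
\text{is a limit of edges bisected by that mirror.}
\end{gathered}
\end{equation}

Let $W$ be the cocompact reflection group generated by $H$ and the inversions in the vertices. We give $S^2$ the round metric seen from the center $o$ of an icosahedron. The $W$-translates of the boundary of a vertex are the {\bf wall circles}. Each bounds a closed {\bf wall disc} on the side away from $o$. Wall discs are nested or disjoint, and the maximal ones are the vertices. For $A\subset S^2$ put
$$
\om(A)=q^{\#\{\text{wall discs containing $A$ in their interior}\}}.
$$
For $g\in W\setminus H$, let $D(g)$ be the smallest wall disc containing $g\Lambda$. Then $g^{-1}(\operatorname{int}D(g))$ is the complement of a vertex $P(g)$. For $g\in H$ put $D(g)=S^2$ and $P(g)=\emptyset$. The map $g$ takes the wall discs disjoint from $P(g)$ bijectively to those in the interior of $D(g)$. So for some $m(g)\geq0$,
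\begin{equation}\label{eq_weight}
\begin{aligned}
\om(gA)&\geq\om(A)&&\text{if $gA$ meets $D(g)$},\\
\om(gA)&=q^{m(g)}\om(A)&&\text{if $A$ misses $P(g)$}.
\end{aligned}
\end{equation}

Every small ball $B$, of radius $r$, has a {\bf chart}. This is an element $g\in W$ such that $10B\subset\operatorname{int}D(g)$, $q^{m(g)}=\om(10B)$, and $g^{-1}$ expands $10B$ by $1/r$, up to a factor depending only on $k$. Indeed, $10B$ meets the copy of $\Lambda$ just inside the smallest wall disc whose interior contains it (or $\Lambda$ itself, if there is none), and we may use cocompactness on the convex hull of that copy. Also $\om(B)/\om(2B)$ is bounded in terms of $k$ and $q$, by local finiteness of the wall planes.

\subsection*{The boundary of $G$}
Let $\mathcal A$ be the set of labelings $a=(a_D)$ of the wall discs by $\{1,\ldots,q\}$, with the uniform product measure $da$. Let $\X$ be the quotient of $\HH^3\times\mathcal A$ in which $(x,a)\sim(x,a')$ when $a$ and $a'$ agree on all walls strictly separating $x$ from $o$. This is a tree of copies of $\C$, with $q+1$ copies along each boundary plane. So $\X$ is CAT$(-1)$, and $G$ acts on it geometrically.

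There is a $1$-Lipschitz projection $\pi:\X\to\HH^3$, with isometric sections $\sigma_a$. These maps extend to the boundaries. The visual metric $d_0$ on $\D G=\D\X$ satisfies
\begin{equation}\label{eq_visual}
d_0(\sigma_az,\sigma_{a'}z')\approx|z-z'|+\max\{\dist(z,\D D):z\in D,\ a_D\neq a'_D\},
\end{equation}
where an empty maximum is $0$. For $z=z'$ this holds because the two rays diverge at the first wall where the labels differ, after which their distance is twice their distance from that wall. The general case follows from the triangle inequality, since $\pi$ is Lipschitz.

The fibers of $\pi:\D G\to S^2$ are totally disconnected, so $\dim\D G\leq2$. Also $\D G$ is connected and properly contains the sphere $\sigma_aS^2$. This proves Theorem \ref{thm_main}(3).

\subsection*{The picture around an edge}
For an edge $e=XY$, let $R_e$ be the open annulus $S^2\setminus(X\cup Y)$. The level curves in $\bar R_e$ of the angle about $e$ are {\bf meridians}. A {\bf sector} is bounded by two meridians, its {\bf ends}, and by arcs of $\D X$ and $\D Y$, its {\bf sides}. A continuum {\bf crosses} a sector if it lies in the closed sector and meets both ends.

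The $k$ mirrors through $e$ give $2k$ meridians. Every second one comes from a face $XYZ$ and passes through $Z$, which we call an {\bf apex} of $e$. These face meridians cut $R_e$ into $k$ {\bf cells}, one for each icosahedron containing $e$. The cell between apexes $Z,Z'$ contains the other eight vertices of its icosahedron. We name them by their neighbors:
\begin{equation}\label{eq_table}
\begin{array}{ll}
X_1:\ X,Z,Z_1,X_3,X_2,\qquad&Z_1:\ Z,X_1,X_3,Y_3,Y_1,\\
X_2:\ X,Z',Z_2,X_3,X_1,&Z_2:\ Z',X_2,X_3,Y_3,Y_2,\\
X_3:\ X_1,X_2,Z_2,Y_3,Z_1,&
\end{array}
\end{equation}
and likewise with the letters $X,Y$ exchanged. The middle meridian of the cell passes through $X_3$ and $Y_3$, and separates $X_1,Y_1,Z_1$ from $X_2,Y_2,Z_2$.

The {\bf neck} of $e$, seen from a point off its axis, is the sector of angle $3\pi/2$ opposite that point. Unless stated otherwise, necks are seen from the center of the icosahedron under discussion. As $k\to\infty$, the view from this center converges to the icosahedral circle packing, and the necks shrink to its points of tangency, since the edges recede to infinity. The same holds for any gallery of boundedly many icosahedra. We read off inclusions and disjointness among nearby vertices, necks and cells from this limit.

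\subsection*{Discussion of the proof}
We construct a $p$-energy on $(S^2,\om)$, at the critical exponent, that is exactly invariant under $H$. Let $u$ be its equilibrium potential between two adjacent vertices. We want to give each ball of $\D G$ a diameter comparable to the oscillation of $u$ on its projection. This needs two facts.
\begin{itemize}
\item The oscillation of $u$ is doubling (Proposition \ref{prop_compact}). This follows from the nonplanarity of $K_{3,3}$, as in proofs of Tutte's embedding theorem \cite{Tu}.
\item A curve along which $u$ is nearly constant is very long (Proposition \ref{prop_long}). For large $q$ the function $u$ is nearly constant on vertices, and for large $k$ each of these values is nearly the midpoint of the extreme neighboring values. A level curve passing between two vertices must then pass between at least $k/200$ smaller pairs, each with a definite fraction of the original drop in potential.
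\end{itemize}
The main difficulty is to exclude level curves that run only \emph{through} vertices. A reflection argument leaves two candidates: mirrors, and curves following a pentagon of the icosahedron. The first are handled by (\ref{eq_parity}), and the second by a computation.

Several ingredients have precedents. Weighted modulus on an apartment was introduced by Clais \cite{Cl}. The use of reflections to spread a curve, and of planarity to obtain supermultiplicativity, follows Bourdon--Kleiner \cite{BK}. Harmonic functions are linked to attainment problems in \cite{KM,MS,AEBR}. David--Eriksson-Bique \cite{DEB} showed that a Loewner metric on their ``pillow space'', which resembles $\D G$, would produce a plane of analytic dimension $1$. Kleiner--Schioppa \cite{KS} bound a chain metric from below by combining one horizontal Lipschitz function with the inefficiency of vertical chains; Section \ref{sec_metric} uses the same dichotomy.

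\subsection*{Notational conventions}
The letter $C$ and the symbol $O(\cdot)$ denote absolute constants, unless we say otherwise. Constants in $\lesssim$ and $\approx$ may depend on $k,q,p$. We write $\osc_Af=\sup_Af-\inf_Af$, and $\vee,\wedge$ for maximum and minimum. A \emph{cutoff} for a pair of sets is a continuous map $S^2\to[0,1]$ equal to $1$ on the first and $0$ on the second.

\section{Unfolding continua}\label{sec_unfold}

\begin{lemma}\label{lem_meet}
Let $K_n,K_n'$ be continua with nondegenerate Hausdorff limits $K,K'$.
\begin{enumerate}
\item If neither $K$ nor $K'$ lies in a vertex, then there is an $h\in H$ such that $K_n$ meets $hK_n'$ for infinitely many $n$.
\item If every $K_n'$ meets two fixed distinct vertices, then there is a $g\in W$ such that $K_n$ meets $gK_n'\cap D(g)$ for infinitely many $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Claim. If $K$ lies in no vertex and $F_0\subset H$ is finite, there is a finite $F\subset H$ such that, for large $n$, $F_0K_n$ lies in one component of $FK_n$.}

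The set $K\cap\Lambda$ contains two points that do not lie in a common vertex. Let $\ell\subset\C$ be the geodesic joining them. Every proper special subgroup of $H$ is finite or equal to $T$. So the part in $\C$ of a proper residue is uniformly bounded, or stays uniformly close to one boundary plane. Hence there are $z,z'\in\ell$ such that no chamber containing $z$ shares a proper residue with a chamber containing $z'$.

For large $n$, a geodesic with endpoints in $K_n$ meets two such chambers. The reflections in the planes separating these chambers generate $H$. Their mirrors meet $K_n$, so each such reflection $s$ satisfies $sK_n\cap K_n\neq\emptyset$. Writing the elements of $F_0$ as words in these reflections proves the claim, as there are only finitely many pairs of chambers to consider.

(1). Let $F_0$ be the icosahedral group fixing $o$, which contains the antipodal map. The claim gives continua in $FK_n$ and $FK_n'$ that contain antipodal points, and so meet every mirror of $F_0$. Their images in the triangle $S^2/F_0$ both meet all three sides. Therefore they intersect.

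(2). Suppose first that $K$ lies in no wall circle. Let $D(g)$ be the smallest wall disc containing $K$, or $S^2$ if there is none. After passing to subcontinua and a subsequence, we may assume that $K$ lies in the interior of $D(g)$, and still in no smaller wall disc. Apply (1) to $g^{-1}K_n$ and $K_n'$, noting that $D(gh)=D(g)$.

Otherwise $K\subset g\,\D X$ for some $g$ and some vertex $X\neq P(g)$. Choose an edge $XY$, with $Y\ne P(g)$, so close to an interior point of the arc $g^{-1}K$ that the angle about it varies by more than $\pi$ along the arc. Let $r$ be the inversion in $X$. Two consecutive mirrors through $XY$, together with $\D Y$ and $r\D Y$, bound a quadrilateral that $g^{-1}K_n$ crosses from mirror to mirror, for large $n$.

By the claim, some $FK_n'$ contains a continuum joining $X$ to $Y$ in $\bar R_{XY}$. Fold it into the quadrilateral by reflections through $XY$, and add its image under $r$. The result joins the other two sides, so it meets $g^{-1}K_n$. Thus $K_n$ meets some $ghK_n'$ in $D(g)$, or some $grhK_n'$ in $gX=D(grh)$, with $h$ in a finite subset of $H$.
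\end{proof}

\begin{lemma}\label{lem_transfer}
Let $X,Y$ be distinct vertices and $\delta>0$. There is a finite $F\subset W$ with the following property. Suppose $f\in C(S^2)$, $\Sigma$ is compact, and $\Sigma\cap\{f=t\}$ contains a continuum of diameter at least $\delta$ for every $t\in(0,1)$. Then there is a cutoff $\Phi$ for $(X,Y)$ such that, for every round disc $A$,
$$
\osc_A\Phi\leq\sum\{\osc_{gA}f:\ g\in F,\ gA\cap\Sigma\neq\emptyset,\ \om(gA)\geq\om(A)\}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem_meet}(2) and compactness, there is a finite $F$ such that, for every curve $\gamma$ from $Y$ to $X$, the set $\gamma^F=\bigcup_{g\in F}(g\gamma\cap D(g))$ meets every continuum of diameter at least $\delta$. Put $\Phi(x)=1\wedge\inf_\gamma|f(\Sigma\cap\gamma^F)|$, where $\gamma$ runs over curves from $Y$ to $x$ and $|\cdot|$ is Lebesgue measure. The estimate follows from (\ref{eq_weight}) by prolonging curves inside $A$.
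\end{proof}

\section{The critical exponent and the energy}\label{sec_energy}

\subsection{The critical exponent}
Call $f\in C(S^2)$ {\bf straight} if all the sets $\{f\geq t\}$ and $\{f\leq t\}$ are connected. Its level sets are then connected too, since $S^2$ is unicoherent. A cutoff $f$ for two discs $(X,Y)$ can be straightened, following Lebesgue: first replace $f(x)$ by $\inf_\gamma\max_\gamma f$, over curves from $Y$ to $x$, and then replace the result by $\sup_\gamma\min_\gamma f$, over curves from $X$ to $x$. This does not increase the oscillation on any disc.

Let $\B_n$ be the family of balls of radius $2^{-n}$ centered at a maximal $2^{-n}$-separated set. For $p\geq2$ put
$$
S_n(f;U)=\sum_{B\in\B_n,\,B\subset U}\om(B)(\osc_Bf)^p,\qquad S_n(f)=S_n(f;S^2).
$$
Fix an edge $X^*Y^*$, and let $a_n$ be the infimum of $S_n$ over cutoffs for $(X^*,Y^*)$. A closed set separating two given discs contains a continuum of definite diameter. So Lemma \ref{lem_transfer} has the following consequences, the last obtained in a chart.
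\begin{enumerate}
\item[(a)] If $f$ is nonconstant, then $S_n(h)\gtrsim a_n$ for all $h$ uniformly close to $f$, with a constant depending on $f$.
\item[(b)] Any fixed pair of distinct vertices has cutoffs with $S_n\lesssim a_n$.
\item[(c)] If $B$ is a small ball of radius $2^{-n}$, $f$ is straight, and no level set of $f$ lies in $2B$, then for $l$ larger than a constant,
\begin{equation}\label{eq_local}
a_l\,\om(B)(\osc_Bf)^p\lesssim S_{n+l}(f;3B\setminus\tfrac12B).
\end{equation}
\end{enumerate}

\begin{proposition}\label{prop_critical}
There is a $p\geq2$ such that $\inf_na_n>0$, and any two disjoint compact sets have a cutoff $\chi$ with $\sup_nS_n(\chi)<\infty$.
\end{proposition}

\begin{proof}
For a curve family $\Gamma$, let $M_n(\Gamma)$ be the infimum of $\sum_{\B_n}\om(B)\varrho(B)^p$ over all $\varrho\geq0$ whose sum over the balls meeting any curve of $\Gamma$ is at least $1$. Let $m_n$ be this modulus for the curves of diameter at least $\delta$, where $\delta$ is small. Taking distance functions shows that $a_n\lesssim m_n$.

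In a chart we see that, for $B\in\B_j$, the curves crossing $2B\setminus B$ have $M_{j+l}\lesssim\om(B)m_l$. Multiplying admissible weights gives
\begin{equation}\label{eq_sub}
M_{j+l}(\Gamma)\lesssim M_j(\Gamma)\,m_l
\end{equation}
for large $j$ and every family of curves of diameter at least $\delta$. So $\lambda(p)=\lim m_n^{1/n}$ exists. It is continuous in $p$ by H\"older's inequality, since $\sum_{\B_n}\om$ grows at most exponentially. Constant weights show that $\lambda(p)<1$ for large $p$, while $\lambda(2)\geq1$ because $\om\geq1$. Choose $p\geq2$ with $\lambda(p)=1$. Then (\ref{eq_sub}) gives $m_n\gtrsim1$. Summing (\ref{eq_local}) for straight cutoffs gives $a_na_l\lesssim a_{n+l}$, and hence $a_n\lesssim1$.

We claim that there are constants $C_j$ and $\eps_j\to0$ with
\begin{equation}\label{eq_split}
m_n\leq C_ja_n+\eps_jm_{n-j}.
\end{equation}
A curve meeting two wall circles of diameter at least $2^{-j}$ joins two boundary circles of one translate of $\Lambda$, from a finite list of pairs. By (b), these curves contribute the first term. Any other curve of diameter at least $\delta$ stays within $2^{-j}$ of the set of points interior to at most $N+1$ wall discs, where $N$ counts the wall discs of diameter at least $\delta$. This set is compact and has zero area, and the balls of $\B_j$ near it have bounded weight. As $p\geq2$, a constant $\varrho$ shows that $M_j\to0$ for these curves. Now (\ref{eq_sub}) gives (\ref{eq_split}).

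It follows that $m_n\lesssim1$, and then that $a_n\gtrsim1$. The bound $m_n\lesssim1$ holds for every smaller $\delta$ by the same argument. So two disjoint discs have straight cutoffs $f_n$ with $S_n(f_n)\lesssim1$. Summing (\ref{eq_local}) over one scale gives $S_j(f_n)\lesssim1$ for $j\leq n$. Summing it over concentric annuli gives $(\osc_Bf_n)^p\lesssim1/j$ for $B\in\B_j$. Hence a subsequence converges uniformly to a cutoff with bounded $S_j$. General compact sets are handled by maxima and minima.
\end{proof}

We fix this exponent $p=p(k,q)$.

\subsection{The energy}
Let $\nu_1$ be the M\"obius invariant measure on round discs, and let $\nu_2=|x-y|^{-4}dx\,dy$ be the invariant measure on two-point sets. For $U$ open and $s>0$ put
$$
E_s(f;U)=s\int_{A\subset U,\ \diam A<1}\om(A)(\osc_Af)^p(\diam A)^s\,d(\nu_1+\tau\nu_2)(A).
$$
The normalization is that of \cite{BBM}. For uniformly bounded functions, the sets $A$ above any fixed size contribute an amount tending to $0$ with $s$. Up to such errors, the disc term on $S^2$ is comparable to $s\sum_n2^{-sn}S_n(f)$, and dominates a multiple of the pair term. We fix $\tau=\tau(k,q)>0$ so small that it dominates the pair term itself. The pair term serves only to give strict convexity.

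Fix a nonprincipal ultrafilter. For $f\in C(S^2)$ define
$$
\E(f;U)=\inf\bigl\{\lim_jE_{1/j}(f^j;U):\ f^j\in C(S^2),\ f^j\to f\text{ uniformly on }U\bigr\},
$$
with both limits along the ultrafilter, and put $\E(f)=\E(f;S^2)$. Then $\E(\cdot\,;U)^{1/p}$ is a seminorm, possibly infinite, and is lower semicontinuous under uniform convergence. In $U$ the energy is monotone, and superadditive on disjoint sets. A M\"obius map changes $(\diam A)^s$ by a factor tending uniformly to $1$, so (\ref{eq_weight}) gives
\begin{equation}\label{eq_invariant}
\E(f;gU)=q^{m(g)}\E(f\circ g;U)\qquad\text{if $U$ misses $P(g)$}.
\end{equation}
In particular $\E$ is $H$-invariant. Let $\kappa$ be the infimum of $\E$ over cutoffs for a pair of adjacent vertices. By Proposition \ref{prop_critical}, $0<\kappa<\infty$.

\begin{lemma}[Gluing]\label{lem_glue}
Let $f,f_1,\ldots,f_m\in C(S^2)$, and let $U,U_i$ be open. Suppose each point of $\bar U$ has a neighborhood $V$ such that, on $V\cap U$, $f$ is built by maxima and minima from constants and from functions $f_i+\mathrm{const}$ with $V\cap U\subset U_i$. Then $\E(f;U)\leq\sum_i\E(f_i;U_i)$.
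\end{lemma}

\begin{proof}
Take a finite partition of unity $\{\chi_V\}$ on $\bar U$ with $\sup_nS_n(\chi_V)<\infty$. Substitute approximants $f_i^j$ into the local formulas to obtain $f_V^j$, and put $f^j=\sum\chi_Vf_V^j$. For small $A\subset U$,
$$
\osc_Af^j\leq\max_{i:\,A\subset U_i}\osc_Af_i^j+o(1)\sum_V\osc_A\chi_V .
$$
Integrate, and use Minkowski's inequality.
\end{proof}

If $f=t$ on the boundary of an open set, then replacing $f$ by $t$ on that set does not increase the energy: clamp $f$ there to $[t-\eps,t+\eps]$, apply the lemma, and let $\eps\to0$. Straightening is a uniform limit of such operations, so it does not increase the energy either.

\begin{lemma}\label{lem_strict}
If $\zeta\neq0$ has compact support in $U\neq S^2$, and $f,f+\zeta$ have finite energy on $U$, then $2\E(f+\zeta/2;U)<\E(f;U)+\E(f+\zeta;U)$.
\end{lemma}

\begin{proof}
By Clarkson's inequality, it suffices to bound the pair term of $E_s(h;U)$ from below, for small $s$ and all $h$ close to $\zeta$. Replacing $h$ by $\operatorname{sgn}(h)(|h|-\eps)^+$, we may assume it vanishes off the support of $\zeta$. Let $h_n$ be its average over balls of radius $2^{-n}$. For $n\geq n_0(\zeta)$, (a) and Jensen's inequality give
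$$
1\lesssim S_n(h_n)\lesssim2^{4n}\iint_{|x-y|\leq2^{2-n}}\om(\{x,y\})|h(x)-h(y)|^p\,dx\,dy .
$$
Multiply by $s2^{-sn}$ and sum.
\end{proof}

\begin{lemma}\label{lem_annulus}
There is a $C_k$, depending only on $k$, with the following property. Let $B$ be a small ball, and suppose $f\leq t$ on one continuum joining $B$ to $\D(2B)$ and $f\geq t+\ell$ on another. Then
$$
\kappa\,\om(10B)\,\ell^p\leq C_k^p\,\E(f;3B\setminus\tfrac12\bar B).
$$
\end{lemma}

\begin{proof}
Let $f^j$ approximate $f$. Every loop around the annulus $2B\setminus B$ meets both continua. So each level of $f^j$ in $[t+\ell/3,t+2\ell/3]$ contains a continuum joining the two boundary circles. Pass to a chart and apply Lemma \ref{lem_transfer}, where $F$ depends only on $k$. The resulting cutoffs for $(X^*,Y^*)$ are equicontinuous, so they have a uniform limit. Its energy is at least $\kappa$, and at most twice the limit of the disc terms. That limit is at most $(3|F|/\ell)^p\om(10B)^{-1}\lim E_{1/j}(f^j;3B\setminus\frac12\bar B)$.
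\end{proof}

\section{Cutoff functions around an edge}\label{sec_cutoff}

For each edge $XY$, fix a cutoff $\psi_{XY}$ of energy at most $2\kappa$ that equals $1$ near $X$ and $0$ near $Y$. The next lemma says that cutting off in the angular direction costs much less.

\begin{lemma}\label{lem_theta}
For every closed sector of an edge $e$, there is a continuous $\theta:S^2\to[0,1]$ that equals $1$ on the sector, vanishes at the points of $\bar R_e$ at angle at least $1/100$ from it, and satisfies
$$
\E(\theta;R_e)\leq(Ck^{-1/2})^p\kappa .
$$
\end{lemma}

\begin{proof}
Let $\Theta$ be the supremum, over sectors, of the infimal energy of such functions. It is finite by Proposition \ref{prop_critical}.

Let $Z$ be an apex of $e=XY$, and let $s$ be the reflection bisecting $XZ$. The disc bounded by its mirror on the side of $Z$ lies strictly between the neighboring face meridians. (In the limiting packing, with $X,Y$ half-planes at distance $1$, this disc has center $Y\cap Z$ and radius $1$, and the cells have width $2\cos(\pi/5)>1$.) Let $\chi$ be $(\psi_{ZX}-\psi_{ZX}\circ s)^+$ on this disc and $0$ elsewhere. Then $\chi=1$ near $Z$, and $\E(\chi)\leq2^{p+1}\kappa\leq3^p\kappa$.

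Take functions $\theta',\theta''$ as in the statement for the middle thirds of the necks of $XZ$ and $YZ$. Then $\beta=\chi\vee\theta'\vee\theta''$ equals $1$ near the face meridian through $Z$, and vanishes on $\bar R_e$ outside the two adjacent cells. By Lemma \ref{lem_glue}, its energy on $R_e$ is at most $3^p\kappa+2\Theta$, up to an arbitrarily small error.

In each of the two margins of angle $1/100$, choose $L\geq k/2000$ apexes whose adjacent cells are all distinct. Change each $\beta$ to be $1$ on the side facing the given sector, and average the $L$ functions in each margin. Their transition regions are disjoint, so
$$
\Theta\leq2L^{1-p}(3^p\kappa+2\Theta).
$$
Since $p\geq2$ and $L$ is large, this gives $\Theta\leq(6L^{-1/2})^p\kappa$.
\end{proof}

\begin{corollary}\label{cor_sector}
\mbox{}
\begin{enumerate}
\item If a sector $Q$ has angle at least $1/10$, and $f\geq t+\ell$ on one side and $f\leq t$ on the other, then $\kappa\ell^p\leq C\E(f;Q)$.
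\item $2^p\leq18k$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1). After truncating and rescaling, with an arbitrarily small loss, $f$ is $1$ near one side and $0$ near the other. Take $\theta$ supported between the ends of $Q$ and equal to $1$ on a sector of angle $1/20$. The maximum of $200$ suitable rotations of $f\wedge\theta$ about the edge extends by constants to a cutoff. So $\kappa\leq200(\E(f;Q)+\E(\theta;R_e))$, and the last term can be absorbed.

(2). The paths $Z,X_1,X_2,Z'$ in the $k$ cells of $XY$ form a cycle of $3k$ neighbors of $X$. Let $f_X$ be the minimum of the functions $\psi_{XV}$, for vertices $V$ of the cycle, and of $1-\theta$, for the middle thirds of the necks of its edges. It vanishes near a loop separating $X$ from $Y$. Set it equal to $0$ beyond that loop. Then $\E(f_X)\leq9k\kappa$. Define $f_Y$ symmetrically. The supports are disjoint, so the cutoff $(1+f_X-f_Y)/2$ has energy at most $18k2^{-p}\kappa$.
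\end{proof}

By (2), the constant $C_k^p$ in Lemma \ref{lem_annulus} is bounded independently of $q$.

\section{The potential and its blow-ups}\label{sec_potential}

Straight cutoffs for $(X^*,Y^*)$ of energy at most $2\kappa$ are equicontinuous, uniformly in $q$. This follows by summing Lemma \ref{lem_annulus} over disjoint concentric annuli. So there is a straight cutoff $u$ with $\E(u)=\kappa$. We fix one.

A {\bf solution} is a function $v=a\,u\circ g+b$, where $a\neq0$ and $D(g)$ lies in a vertex other than $X^*,Y^*$. Its {\bf pole} is $P(g)$. Solutions are straight. Each of their level sets meets the pole, since no level set of $u$ lies in $D(g)$. If an open set $U$ misses the pole, a {\bf truncation} on $U$ is a function $(v-t)1_V$, where $V$ is a union of components of $U\cap\{v>t\}$.

\begin{lemma}\label{lem_compare}
Let $v$ be a solution, and let $U$ miss its pole.
\begin{enumerate}
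\item Let $\phi\in C(S^2)$, let $V\Subset U$ be a union of components of $\{v>\phi\}$, and put $\zeta=(v-\phi)1_V$. Then $\E(\phi+\zeta;U)\leq\E(\phi;U)$.
\item If $v'$ is a constant, or a solution whose pole misses $U$, then no component of $\{v>v'\}$ is relatively compact in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). By (\ref{eq_invariant}) we may take $v=\pm u$ and $U\subset R_{X^*Y^*}$. On any set,
$$
\osc(f\vee h)^p+\osc(f\wedge h)^p\leq\osc(f)^p+\osc(h)^p .
$$
Apply this to approximants $v^j$ and $\phi^j+\eps$, on small sets meeting the support of $(v^j-\phi^j-\eps)^+1_V$. With $\zeta_\eps=(\zeta-\eps)^+$, we get
$$
\E(v-\zeta_\eps)+\E(\phi+\zeta_\eps;U)\leq\E(v)+\E(\phi;U).
$$
By minimality $\E(v-\zeta_\eps)\geq\E(v)$. Let $\eps\to0$.

(2). Let $\zeta=(v-v')1_V$ for such a component $V$. Applying (1) to $-v'$ with $\phi=-v$ gives $\E(v-\zeta;U)\leq\E(v;U)$; for constant $v'$ this was noted after Lemma \ref{lem_glue}. Applying (1) to $v$ with $\phi=v-\zeta/2$ gives $\E(v;U)\leq\E(v-\zeta/2;U)$. This contradicts Lemma \ref{lem_strict}.
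\end{proof}

We will take limits of sequences in two regimes, with $k$ fixed. In the {\bf fixed regime}, $q$ is constant, and a {\bf fiber} is a point of $S^2$. In the {\bf limit regime}, $q=q_n\to\infty$, and a fiber is a vertex or a buried point, that is, a point of $\hat S$. A set is {\bf saturated} if it is a union of fibers. Assertions are meant for large $n$.

\begin{lemma}\label{lem_regular}
The following hold in both regimes.
\begin{enumerate}
\item Two disjoint compact saturated sets have cutoffs with $\E/\kappa$ bounded independently of $n$.
\item Given a fiber, a neighborhood $U$ of it, and $\eps>0$, there is a smaller neighborhood $U'$ such that $\osc_{U'}w\leq\eps\sup_Uw$ for all truncations $w$ on $U$.
\end{enumerate}
Moreover $2^p\geq k/C$ when $q\geq q_0(k)$.
\end{lemma}

\begin{proof}
(1). Only the limit regime needs proof. The levels $\{u=t\}$, $t\in[1/3,2/3]$, separate $X^*$ from $Y^*$, and stay a definite distance from both by equicontinuity. So no limit of them lies in a vertex. The same is true of curves $\gamma$ joining the two given sets. By Lemma \ref{lem_meet}(1), there is a finite $F\subset H$, independent of $n$, with $\sum_{h\in F}\osc_{h\gamma}u\geq1/3$ for all such $\gamma$. For approximants $u^j$, take $1\wedge4\inf_\gamma\sum_{h\in F}\osc_{h\gamma}u^j$, over curves from the second set to a given point. As in Lemma \ref{lem_annulus}, these cutoffs have a limit of energy at most $2(4|F|)^p\kappa$.

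(2). Assume $\sup w=1$. By (1), take $\chi$ vanishing on a neighborhood $U_1$ of the fiber and equal to $1$ off a compact subset of $U$. Lemma \ref{lem_compare}(1) gives
\begin{equation}\label{eq_cacc}
\E(w;U_1)\leq\E(w\vee\chi;U)\leq\E(\chi).
\end{equation}
Each point with $w>0$ lies on a level continuum reaching $\D U_1$. So Lemma \ref{lem_annulus}, summed over concentric annuli, gives a modulus of continuity on compact subsets of $U_1$ that is independent of $n$. This proves (2) for point fibers. If $10B$ is interior to a vertex in $U_1$, then $\om(10B)\geq q$, so the same lemma shows that $\osc_Bw\to0$ in the limit regime. With equicontinuity, this proves (2) for vertices.

The same argument shows that $\osc_Zu\leq1/p$ for all apexes $Z$ of $X^*Y^*$, when $q$ is large. Then $u$ drops by at least $(1-1/p)/2$ across one of $X^*Z$, $ZY^*$. The $k$ necks so obtained are disjoint, and Corollary \ref{cor_sector}(1) gives $k2^{-p}\kappa\leq C\kappa$.
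\end{proof}

\begin{proposition}\label{prop_compact}
In either regime, let $\Omega$ be a saturated domain, and let $v_n$ be solutions whose poles eventually miss each compact subset of $\Omega$. After affine normalization, a subsequence converges locally uniformly on $\Omega$. The limit is constant on fibers, and is not constant on any nonempty saturated open set.
\end{proposition}

\begin{proof}
We work in the sphere of fibers.

{\em Claim. If $v_n$ is bounded on a nonempty open subset of $\Omega$, then it is locally bounded on $\Omega$.}

Suppose not. Pass to a subsequence on which $\sup|v_n|$ is bounded or tends to infinity on each member of a countable basis, with $v_n$ still not locally bounded. Let $\Omega_0$ be a component of the set of points near which $v_n$ is bounded. Level sets reach the poles, so $\Omega\setminus\Omega_0$ contains a nondegenerate continuum. Hence $\Omega_0$ has three distinct accessible boundary points in $\Omega$. Join them by a tripod lying otherwise in $\Omega_0$. Take disjoint neighborhoods $U_i$ of the three points, each missing the other two legs, and take $U_i'$ from Lemma \ref{lem_regular}(2) with $\eps=1/8$. Shorten the legs to end at $y_i\in U_i'\cap\Omega_0$. For some $\lambda$ and large $n$, we have $|v_n|\leq\lambda/2$ on the tripod and $\sup_{U_i'}|v_n|>\lambda$.

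Let $V_i$ be the component of $U_i\cap\{|v_n|<\lambda\}$ containing $y_i$. If $v_n\neq-\lambda$ on $U_i\cap\D V_i$, then $(\lambda-v_n)1_{V_i}$ is a truncation. It is at most $2\lambda$, is at least $\lambda/2$ at $y_i$, and vanishes somewhere in $U_i'$. This is impossible. By symmetry, $y_i$ is therefore joined in $U_i$, through $\{|v_n|<3\lambda/4\}$, to both $\{v_n\geq3\lambda/4\}$ and $\{v_n\leq-3\lambda/4\}$. These two sets are connected. Together with the tripod they give a $K_{3,3}$ minor in the sphere, and the claim follows.

The same argument applies to $n(u-t)$ on $R_{X^*Y^*}$ with $q$ fixed, using sets $U_i$ too small to contain a level set. So $u$ is constant on no open subset of that annulus, and we can normalize $v_n$ to have range of length $1$ containing $0$ on a relatively compact saturated open set. The claim and Lemma \ref{lem_regular}(2) give a convergent subsequence. If the limit were constant on some saturated open set, renormalizing there would contradict the claim.
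\end{proof}

We call these limits {\bf blow-ups}. They satisfy the maximum principle, by Lemma \ref{lem_compare}(2). They also have no local extremum at a fiber: if $v\geq0$ near a fiber where $v=0$, apply Lemma \ref{lem_regular}(2) to $(\lambda-v_n)^+$ and let $\lambda\to0$, to see that $v$ vanishes near that fiber.

\begin{proposition}\label{prop_mirror}
In either regime, suppose the poles $P_n$ converge to a point $\xi$, and $\Omega$ is the complement of its fiber. Let $v$ be a blow-up, and let $M\subset\Omega$ be a mirror. Then there are no $t$ and $x_1,\ldots,x_4\in M$, in cyclic order, with $v(x_1),v(x_3)>t>v(x_2),v(x_4)$.
\end{proposition}

\begin{proof}
Suppose otherwise, with $t=0$ and $|v(x_i)|>3\eps$. Let $s$ be the reflection in $M$, let $M^+$ be the closed disc bounded by $M$ that contains $\xi$, and put $w_n=v_n+v_n\circ s$ and $b=v(s\xi)$. Choose a saturated neighborhood $U\Subset\operatorname{int}M^+$ of $\xi$ on which $|v_n\circ s-b|<\eps$. Fix $\lambda>|b|+\eps$ that exceeds $|v_n|$ on $M^+\setminus U$.

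By Lemma \ref{lem_compare}(2), $x_1$ is joined to $P_n\cup sP_n$ by a path on which $w_n\geq4\eps$. As $w_n$ is $s$-invariant, we can fold the path into $M^+$. On its final portion in $U$ we have $v_n+b\geq3\eps$. The same holds for the other $x_i$, with alternating signs. Let $V$ be the component of $(U\setminus P_n)\cap\{v_n+b>\eps\}$ containing the final portion of the first path. Then $w_n>0$ on $V$.

We claim that $\sup_Vv_n>\lambda$ for large $n$. There are cutoffs equal to $1$ near $P_n$, with supports shrinking to $\xi$ and $\E/\kappa$ bounded. Indeed, write $P_n=h_nX^*$, where the points $h_n^{-1}o$ project to a bounded subset of the plane of $X^*$. Then $h_n$ has bounded distortion on a fixed neighborhood of $X^*$, and we can transport a cutoff from Lemma \ref{lem_regular}(1). If the claim failed, then (\ref{eq_cacc}), with the maximum of this cutoff and one at $\D U$, would bound $\E/\kappa$ for the truncation $(v_n+b-\eps)1_V$ on annuli about $\xi$ of modulus tending to infinity. But the truncation is at least $2\eps$ on the first path, and vanishes on the second. This contradicts Lemma \ref{lem_annulus}.

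So $x_1,x_3$ are joined to $\{v_n=\lambda\}$ in $M^+\cap\{w_n>0\}$, and $x_2,x_4$ are joined to $\{v_n=-\lambda\}$ in $M^+\cap\{w_n<0\}$. The sets $\{\pm v_n\geq\lambda\}$ are connected and miss $M$. So they lie in $M^+$, hence in $U$, and there $\pm w_n>0$ on them. We have joined $x_1$ to $x_3$ and $x_2$ to $x_4$ by disjoint continua in a disc, which is impossible.
\end{proof}

\section{The mean value property}\label{sec_mean}

Let $\eta>0$ be a small absolute constant. From now on $k$ is large in terms of $\eta$, and $q$ is large in terms of $k$. In particular $p$ is large.

A {\bf wheel} consists of a vertex $V$, its hub, and the cycle $V_1,\ldots,V_d$ of its neighbors on the boundary of one icosahedron ($d=5$), or of two icosahedra sharing a face at $V$ ($d=8$). Its region is the domain containing $V$ that is bounded by arcs of the circles $\D V_i$ and by the middle meridians of the necks of $V_iV_{i+1}$. The region contains the necks of the spokes $VV_i$. There are finitely many wheels modulo $H$. So by Lemma \ref{lem_regular}(2) we may assume that
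\begin{equation}\label{eq_flat}
\osc_Vw\leq\eta^2\sup w\qquad\text{for every truncation $w$ on the region.}
\end{equation}

In this section $v$ is a solution or a blow-up, defined (away from the pole) near the closure of the region or sector considered. The statements pass to limits, so we prove them for solutions.

\begin{lemma}\label{lem_mean}
Let $0\leq m\leq m'\leq1$. Suppose $v\leq1$ on the region $U$ of a wheel, $v\leq m'$ on the arcs of the $\D V_i$ in $\D U$, and $v\leq m$ on an arc $\gamma$ crossing the neck of $VV_1$. Then $v\leq(m+m')/2+\eta$ on $V$.
\end{lemma}

The arc $\gamma$ is allowed to be the side of the neck on $\D V_1$.

\begin{proof}
We may assume $v<m$ on $\gamma$. Put $t=(m+m')/2$. By (\ref{eq_flat}), applied to $(v-m)^+$, it suffices to show that $\min_Vv\leq t+\eta/2$. So assume $\gamma$ misses $V$. Take $\theta_i$ and $\theta$ from Lemma \ref{lem_theta} for the middle thirds of the necks of $V_iV_{i+1}$ and $VV_1$. Define
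\begin{align*}
\phi_1&=\bigl(t+(m'-t)\max_i\psi_{V_iV}\bigr)\vee\max_i\theta_i,\\
\phi_2&=\phi_1\wedge\bigl((m+(t-m)\psi_{VV_1})\vee(1-\theta)\bigr).
\end{align*}
Both functions are at least $m$, and equal $t$ near $V$. On $\bar U$ they agree outside the neck of $VV_1$, and $\phi_1\geq v$ on $\D U$. By Lemma \ref{lem_glue}, their energies on $U$ are at most $C\kappa\ell^p$, where $\ell=t-m+Ck^{-1/2}$.

Let $Q$ be the part of the neck between $V$ and $\gamma$. Let $\phi$ be $\phi_2+\eps$ on $Q$ and $\phi_1+\eps$ elsewhere. It is continuous on the closure of $U'=U\cap\{v>m\}$, and exceeds $v$ on $\D U'$. Lemma \ref{lem_compare}(1) gives $\E(v\vee\phi;U')\leq C\kappa\ell^p$.

Now let $f$ be $v\vee\phi$ on $Q$, and $\phi_2+\eps$ on the rest of the neck. By Lemma \ref{lem_glue}, its energy on the middle third of the neck is at most $C\kappa\ell^p$. It equals $m+\eps$ on one side of that sector, and is at least $\min_Vv$ on the other. By Corollary \ref{cor_sector}(1), $\min_Vv-m-\eps\leq C^{1/p}\ell$. This suffices, since $k$ and $p$ are large.
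\end{proof}

\begin{corollary}\label{cor_harnack}
\mbox{}
\begin{enumerate}
\item If $v=O(1)$ on the region of a wheel, and $v=c_i+O(\eta)$ on the arc of $\D V_i$, then $v=\frac12(\max c_i+\min c_i)+O(\eta)$ on the hub.
\item If $v\geq0$ on the region, and $v\geq\lambda$ at a point of the hub or on an arc crossing the neck of a spoke, then $v\geq\lambda/3$ on the hub.
\item Suppose $v\geq0$ on the sector made of four cells on either side of an apex $Z$, and $v\leq\lambda$ on its sides. Then $v\leq\max(\lambda,3^7\min_Zv)$ on the two cells adjacent to $Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply the lemma to affine images of $\pm v$. For (2), apply it, or (\ref{eq_flat}), to $1-v/\lambda$.

For (3), suppose $v>\lambda'>\lambda$ at a point of the two cells. By the maximum principle, a path on which $v>\lambda'$ runs from there to an end of the sector. It meets the second apex in that direction, or crosses one of the two necks joining that apex to the sides. By (2), $v\geq\lambda'/3$ on that apex. Consecutive apexes are joined by the path $Z,X_1,X_2,Z'$, so six more applications of (2) finish the proof. Here and below, wheels at apexes have $d=8$, and wheels at the other vertices of a cell have $d=5$.
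\end{proof}

\begin{lemma}\label{lem_neck}
Suppose $v\leq1$ on a sector of angle $1/2$, and $v\leq0$ on its sides. Then $v\leq\eta$ on the middle subsector of angle $1/10$.
\end{lemma}

\begin{proof}
We may assume $v<0$ on the sides. Take $\theta$ vanishing near the ends and equal to $1$ at angle at least $1/50$ from them. Lemma \ref{lem_compare}(1) with $\phi=1-\theta$ bounds the energy of $v^+$ on this inner sector by $(Ck^{-1/2})^p\kappa$. If $v>\eta$ at a point of the middle subsector, then by the maximum principle an arc on which $v>\eta$ crosses a part of the inner sector of angle $1/10$. Change $v^+\wedge\eta$ to $\eta$ on one side of the arc. Corollary \ref{cor_sector}(1) then gives $\eta\leq Ck^{-1/2}$, a contradiction.
\end{proof}

\section{The level sets}\label{sec_level}

\subsection{Active sectors}
\begin{definition}
Let $v$ be a blow-up in the fixed regime, and let $K\subset\{v=0\}$. A closed sector of angle $1/2$ in the domain of $v$ is {\bf active}, with {\bf drop} $a+b>0$, if $a,b\geq0$ and:
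\begin{itemize}
\item $a\leq v\leq(1+\eta)a$ on one side, and $b\leq-v\leq(1+\eta)b$ on the other.
\item $|v|\leq3^8(a+b)$ on the sector.
\item A subcontinuum of $K$ crosses the sector.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem_children}
An active sector contains at least $k/200$ disjoint active sectors, each with at least $1/8$ of its drop. Their vertices are vertices of the original sector, or miss $K$.
\end{lemma}

\begin{proof}
Normalize $v$ affinely so that it is $1+O(\eta)$ on the side in $\D X$ and $-1+O(\eta)$ on the side in $\D Y$. Then $K$ lies at a level $t\in[-1,1]$. By Lemma \ref{lem_neck}, $|v|\leq1+O(\eta)$ on the middle subsector of angle $1/10$. Consider a cell well inside it. By Corollary \ref{cor_harnack}(1), $v=O(\eta)$ on its apexes, and the values on the other eight vertices satisfy the midpoint equations for (\ref{eq_table}), up to $O(\eta)$. With boundary values $1,-1,0,0$ at $X,Y,Z,Z'$, the exact equations have the solution
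$$
X_1,X_2\mapsto\tfrac12,\quad X_3\mapsto\tfrac16,\quad Z_1,Z_2\mapsto0,\quad Y_3\mapsto-\tfrac16,\quad Y_1,Y_2\mapsto-\tfrac12 .
$$
It is unique, by the argument of \cite{LLPSU}. Namely, if $f,f'$ are solutions, take a vertex maximizing $f-f'$, and among those one maximizing $f$. If it is one of the eight, the equations show that its neighbors have the same two properties. So the maximum is attained at a boundary vertex. By compactness, the values of $v$ are within $1/1000$ of those above, if $\eta$ is small.

Suppose $|t|\leq1/12$. Join the two sides by an arc through $X_1,X_3,Y_3,Y_1$ and the middle meridians of the intervening necks. The crossing continuum meets this arc. It misses the four vertices, on which $|v-t|\geq1/13$. By Lemma \ref{lem_neck}, it misses all five meridians except that of $X_3Y_3$. So it crosses a sector of angle $1/2$ adjacent to that meridian. This sector has drop at least $1/4$, and it is active by (\ref{eq_flat}).

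If $t>1/12$, use an arc through $Z$ instead. We obtain an active sector of $XZ$ with drop at least $1/2$; the condition on the side in $\D X$ is inherited. The case $t<-1/12$ is symmetric. Taking every second cell gives the stated number of disjoint sectors.
\end{proof}

\subsection{Finding one active sector}

\begin{lemma}\label{lem_wall}
If a blow-up $v$ in the fixed regime vanishes on an arc $K$ of the boundary of a vertex $Y$, then there is an active sector for $(v,K)$.
\end{lemma}

\begin{proof}
Magnify $v$ at an interior point of $K$ by elements of the stabilizer of $Y$. By Proposition \ref{prop_compact} and a diagonal argument, we obtain a blow-up $v'$ whose poles converge to some $\xi\in\D Y$, and which vanishes on $\D Y\setminus\{\xi\}$.

Take a small mirror orthogonal to $\D Y$, away from $\xi$. It has two arcs off $\D Y$. On neither does $v'$ vanish identically, since it would then vanish on a half-disc. By Proposition \ref{prop_mirror}, the two arcs cannot both carry values of the same strict sign. So, after a change of sign, $v'\geq0$ on the arc outside $Y$, and hence on the half-disc it bounds.

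Choose a neighbor $X$ of $Y$ such that the neck of $XY$ seen from $\xi$ lies in the closed half-disc, as does an $H$-translate of a fixed small neighborhood of $X^*$ containing $X$. By Lemma \ref{lem_regular}(2) applied to $(\max_Xv'-v')^+$, and since $q$ is large, $\min_Xv'\geq\frac12\max_Xv'>0$. Let $Z$ be an apex in the middle of the neck. By Corollary \ref{cor_harnack}(2) and (3), we have $\min_Zv'>0$, and $v'\leq3^7\min_Zv'$ on the adjacent cells. So, by (\ref{eq_flat}), a sector in the neck of $ZY$ is active with $b=0$, with room to spare. The magnifications of $v$ vanish exactly on its side in $\D Y$, so it is eventually active for them.
\end{proof}

\begin{proposition}\label{prop_limit}
In the limit regime, let $v,\xi,\Omega$ be as in Proposition \ref{prop_mirror}. Let $K\subset\{v=0\}$ be a saturated continuum that is not a fiber. Then there is an edge $XY$ with $v(X)>0>v(Y)$, and a closed sector of it in $\Omega$ of angle $3/2$, such that $K$ meets its middle meridian and $|v|\leq3^7(v(X)-v(Y))$ on it.
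\end{proposition}

\begin{proof}
In this proof necks are seen from $\xi$, except those used to define wheels. For the edges of an icosahedron whose cell lies in such a neck, other than the edge of that neck, this changes the angle by only $O(1/k)$. If icosahedra tend to a point of $\Lambda\cap\Omega$, their vertices and necks tend to that point in $\hat S$.

A set {\bf cuts} an edge if it meets, off the two vertices, every path joining them in the neck. Only finitely many mirrors meet both the fiber of $\xi$ and a given compact saturated neighborhood of $K$; call them \emph{bad}. A vertex in that neighborhood is \emph{generic} if it meets no bad mirror.

Let $XY$ be an edge with a generic vertex. By Proposition \ref{prop_mirror}, $v\geq v(X)\wedge v(Y)$ on at least one of any two opposite mirror meridians. By the maximum principle, the mirror meridians with this property form an interval, when ordered starting from $\xi$. In particular
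\begin{equation}\label{eq_long}
\begin{gathered}
v\geq v(X)\wedge v(Y)\\
\text{on a sector of the neck of angle }\pi/2-O(1/k).
\end{gathered}
\end{equation}
The same statements hold for $-v$.

\medskip
{\em Step 1. If $\{v=0\}$ cuts such an edge, then $v(X)v(Y)<0$.}

If $v(X)\wedge v(Y)\geq0$, then (\ref{eq_long}) gives a fiber at which $v$ vanishes and has a local minimum. This is impossible. Argue likewise for $-v$.

\medskip
{\em Step 2. There is an edge with generic vertices such that $K$ cuts it or contains both its vertices.}

Suppose first that all buried points of $K$ lie on bad mirrors. Buried points are dense in the image of $K$ in $\hat S$, so that image lies in a finite union of circles, and contains an arc of one. By (\ref{eq_parity}), the arc cuts arbitrarily small edges bisected by its mirror. Their vertices miss that mirror, and can be chosen to miss the other bad mirrors.

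Otherwise take a buried point of $K$ on no bad mirror, and work in a saturated neighborhood of it in which all vertices are generic. Take a Jordan curve of buried points there that separates two points of $K$. Pushing it slightly into $\C$ gives a closed gallery of icosahedra close to it. Suppose the assertion fails for all their edges. Then the vertices contained in $K$ are pairwise nonadjacent in each icosahedron, so a closed edge path avoiding them follows the gallery. Each of its edges can be traversed in its neck without meeting $K$. This gives a loop missing $K$ that is uniformly close in $\hat S$ to the Jordan curve, a contradiction.

\medskip
{\em Step 3. $K$ cuts an edge with generic vertices.}

We may assume that $X,Y\subset K$, for an edge found in the second part of Step 2. So all vertices in its neck are generic. Number its mirror meridians $L_1,\ldots,L_{2k}$, with $\xi$ between $L_{2k}$ and $L_1$. Those on which $v\geq0$ form an interval with at least $k$ elements, and so do those on which $v\leq0$. The intervals share at most one element, since $v$ vanishes on no sector. After changing the sign and the orientation if necessary, $v\geq0$ from $L_2$ to $L_k$, $v\leq0$ from $L_{k+1}$ to $L_{2k-1}$, and $L_k$ is the face meridian through an apex $Z$. Thus $L_{k+1}$ is the middle meridian of a cell, whose vertices we name as in (\ref{eq_table}).

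Any path in the open sector from $L_2$ to $L_{2k-1}$ that joins $\{v>0\}$ to $\{v<0\}$ meets $K$. Indeed, by the maximum principle its ends can be continued in $\{v>0\}$ and $\{v<0\}$ to points near the fiber of $\xi$, and joined there. The first continuation misses $L_{2k-1}$, and the second misses $L_2$. So the resulting loop winds once around $R_{XY}$, and separates $X$ from $Y$. It therefore suffices to find an edge near $L_k$ whose vertices have strictly opposite signs.

{\em Case 1: $v(Z)=0$.} We have $v\geq0$ on $L_k$. By Proposition \ref{prop_mirror}, $v$ vanishes on one of the two arcs of $L_k\setminus Z$. By (\ref{eq_parity}), this arc cuts a small edge, and Step 1 applies.

{\em Case 2: $v(Z)>0$.} As $v$ has no local extremum, it is negative on $X_2$, $Y_2$ and $Z'$. If $v(X_1)\neq0$, then $ZX_1$ or $X_1X_2$ is the desired edge. The same applies to $Y_1$, and if $v(Z_1)<0$ we can use $ZZ_1$. So assume
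$$
v(X_1)=v(Y_1)=0,\qquad z:=v(Z_1)\geq0 .
$$
Put $a=v(Z)$ and $b=-v(Z')$, and normalize so that $a+b=1$.

We first bound $v$ near the cell. The wheel at $Z'$ lies on the negative side of $L_{k+1}$. So Corollary \ref{cor_harnack}(2) and (3) give $-v\leq Cb$ on the fifth face meridian past $Z'$. By the maximum principle, $v+Cb\geq0$ from $L_2$ to that meridian. Applying the same corollary to $v+Cb$ bounds $v$ above on the fifth face meridian before $Z$. Hence $v=O(1)$ between these two meridians.

Let $x_2,y_2,z_2,x_3,y_3\geq0$ be the values of $-v$ on $X_2,Y_2,Z_2,X_3,Y_3$. By Corollary \ref{cor_harnack}(1), the following hold up to $O(\eta)$, as do the relations obtained by exchanging $x$ and $y$:
\begin{gather*}
2x_2=\max(b,z_2,x_3),\qquad 2x_3=\max(x_2,z_2,y_3)-z,\\
2z_2\leq\max(b,x_2,y_2,x_3,y_3)+x_2,\\
2z=a-\max(x_3,y_3),\qquad \max(a,z)=\max(x_2,x_3).
\end{gather*}
Suppose they hold exactly. The first three show that none of the five values exceeds $b$. So $x_2=y_2=b/2$, then $z_2\leq3b/4$, and then $x_3,y_3\leq3b/8$. The last two give $a=b/2$ and $b/16\leq z\leq b/4$. The second now gives $x_3\geq b/8$. Since $b=2/3$, compactness shows that $z>0$ and $x_3>0$ for the approximate relations too, when $\eta$ is small. Thus $Z_1X_3$ is the desired edge.

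\medskip
{\em Step 4. The bound on the sector.}

Let $K$ cut $XY$, where $X,Y$ are generic and $v(X)>0>v(Y)$. Apply Corollary \ref{cor_harnack}(3) to $v-v(Y)$ on the sector in (\ref{eq_long}). If $v(Z)\leq v(X)$ for all apexes at least four cells from its ends, we are done. Otherwise $v(Z)>v(X)$ for such an apex. As $Z$ misses $K$, one of $XZ$, $ZY$ is cut by $K$. By Step 1 it is $ZY$. On its neck $0\leq v-v(Y)\leq3^7(v(Z)-v(Y))$, as required.
\end{proof}

\begin{corollary}\label{cor_active}
Let $q\geq q_0(k)$, let $v$ be a blow-up in the fixed regime, and let $K\subset\{v=0\}$ be a nondegenerate continuum. Then for some $g\in W$, a restriction of $v\circ g$ is a blow-up with an active sector for $g^{-1}K$.
\end{corollary}

\begin{proof}
If $D(g)$ meets the domain $\Omega$ of $v$, then $v\circ g$ is a blow-up on each component of $g^{-1}(\Omega\cap\operatorname{int}D(g))$. So Lemma \ref{lem_wall} applies when $K$ lies in a wall circle. Otherwise use the smallest wall disc containing $K$ to arrange, after shrinking $K$, that it has nondegenerate image in $\hat S$. Then it contains a buried point.

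The ray from $o$ to that point returns at arbitrarily late times to a definite distance from $\D\C$, since it does not stay near one boundary plane. Move these points into a fixed compact subset of the interior of $\C$ by elements of $H$. The rays subconverge to a geodesic through that compact set. The translates of $K$ accumulate at both its endpoints, and the translates of the poles shrink to the initial one.

If the corollary failed for some $q_n\to\infty$, a diagonal argument and Proposition \ref{prop_compact} would therefore give counterexamples $(v_n,K_n)$ with the following properties. The $v_n$ converge to a blow-up $v$ as in Proposition \ref{prop_limit}, and subcontinua of the $K_n$ converge to a continuum in its domain that lies in no vertex. Apply that proposition to the saturation of this continuum. For large $n$, the continuum $K_n$ misses $X$ and $Y$, comes within one cell of the middle meridian, and leaves the sector, since it has points near $\xi$. So it crosses a subsector of angle $1/2$. This subsector is active for $v_n$, a contradiction.
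\end{proof}

\subsection{Length of level sets}
We now fix $q\geq q_0(k)$. Fix also a wall disc $D^*$ in the interior of a vertex other than $X^*,Y^*$. For balls centered in $D^*$ put $\rho(B)=\osc_Bu$. Applying Proposition \ref{prop_compact} in charts gives, for some $c>0$,
\begin{equation}\label{eq_doubling}
\rho(2B)\lesssim\rho(B),\qquad\rho(cB)\leq\tfrac12\rho(B).
\end{equation}
For a continuum $K\subset D^*$, let $B_K$ be a ball of radius $\diam K$ centered on $K$.

\begin{proposition}\label{prop_long}
For every $N$ there is an $\eps>0$ with the following property. Let $K\subset D^*$ be a continuum with $0<r=\diam K\leq\eps$ and $\osc_Ku\leq\eps\rho(B_K)$. Then there are balls $B_i$ centered on $K$, with radii in $[\eps r,r/10]$ and disjoint doubles, such that $\sum\rho(B_i)\geq N\rho(B_K)$.
\end{proposition}

\begin{proof}
Otherwise, charts and Proposition \ref{prop_compact} give a blow-up $v$ and a nondegenerate continuum $K\subset\{v=0\}$ such that $\sum\osc_{B_i}v$ is bounded over all finite families of small balls centered on $K$ with disjoint triples. By (\ref{eq_doubling}), this property is preserved by elements of $W$. So by Corollary \ref{cor_active} we may assume there is an active sector. Iterating Lemma \ref{lem_children} $m$ times gives disjoint active sectors whose drops add up to at least $(k/1600)^m$ times the first.

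In each of them choose a point of $K$ on the middle meridian $L$. Let $Q$ be the complementary closed sector of the same edge. All the pairs $(L,Q)$ are M\"obius equivalent, and $Q$ contains the complement of the first sector in its annulus. Hence $\dist(L,Q)\gtrsim\diam L$. The other chosen points lie in $Q$. So balls about the chosen points, with radii a fixed small multiple of $\diam L$, have disjoint triples. By doubling, the oscillation of $v$ on each is at least a fixed multiple of the drop. Letting $m\to\infty$ gives a contradiction.
\end{proof}

\section{The metric and the Loewner property}\label{sec_metric}

In this section we prove parts (1) and (2) of Theorem \ref{thm_main}.

\begin{lemma}\label{lem_content}
If a continuum $K\subset D^*$ is covered by finitely many balls $A_j$ centered in $D^*$, then $\sum_j\rho(A_j)\gtrsim\rho(B_K)$.
\end{lemma}

\begin{proof}
Take $N$ large compared with the doubling constant, and let $\eps$ be given by Proposition \ref{prop_long}. By doubling we may assume $r=\diam K\leq\eps$. We count only the balls meeting $K$. If one of them has radius at least $\eps r/2$, use doubling. If $\osc_Ku\geq\eps\rho(B_K)$, use $\osc_Ku\leq\sum\rho(A_j)$. These two cases determine the constant.

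Otherwise take the balls $B_i$ of the proposition, and subcontinua $K_i\subset K\cap B_i$ joining their centers to their boundaries. Then $\sum\rho(B_{K_i})\geq\rho(B_K)$, and no $A_j$ meets two of the $K_i$. So the estimate for the $K_i$ implies it for $K$, with the same constant. Diameters shrink by a factor of at least $5$ at each step, so the induction terminates.
\end{proof}

Let $\iota:S^2\to D^*$ be the identity on $D^*$ and the inversion in $\D D^*$ outside it, and put $\Pi=\iota\circ\pi:\D G\to D^*$. For $x\in\D G$ let $\tilde\rho(x,r)=\rho(B(\Pi x,r))$. Define $d(x,y)$ to be the infimum of $\sum\tilde\rho(x_j,r_j)$ over finite chains of $d_0$-balls $B(x_j,r_j)$ joining $x$ to $y$.

By (\ref{eq_visual}), a chain can change its label at $D$ only by approaching $\D D$. So its projection under $\pi$, with radii enlarged by a fixed factor, has diameter $\gtrsim d_0(x,y)$. The map $\iota$ is Lipschitz, and preserves the diameters of continua up to a constant. So Lemma \ref{lem_content} gives
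\begin{equation}\label{eq_metric}
d(x,y)\approx\tilde\rho(x,d_0(x,y)).
\end{equation}
With (\ref{eq_doubling}), this shows that $d$ is a metric quasisymmetric to $d_0$.

\begin{lemma}
$(\D G,d)$ is Ahlfors $p$-regular, and $p$ is its Ahlfors regular conformal dimension.
\end{lemma}

\begin{proof}
Let $B$ be a small ball centered in $D^*$. For large $n$,
$$
\om(B)\rho(B)^p\lesssim S_n(u;3B)\lesssim\E(u;4B)\lesssim\om(B)\rho(B)^p .
$$
The first inequality is (\ref{eq_local}), the second follows from Lemma \ref{lem_annulus}, and the third from (\ref{eq_cacc}) in a chart, together with doubling. The inversion in $\D D^*$ is bilipschitz and changes $\om$ by a bounded factor. So a weak limit $\mu$ of the measures
$$
\sum_{B(z,2^{-n})\in\B_n}\om(B(z,2^{-n}))\,\rho(B(\iota z,2^{-n}))^p\,\delta_z
$$
satisfies $\mu(B(z,r))\approx\om(B(z,r))\rho(B(\iota z,r))^p$. Let $\tilde\mu=\int(\sigma_a)_*\mu\,da$. By (\ref{eq_visual}), the $d_0$-ball of radius $r$ about $x=\sigma_az$ has measure
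$$
\approx\mu(B(z,r))/\om(B(z,r))\approx\tilde\rho(x,r)^p .
$$
By (\ref{eq_metric}) and (\ref{eq_doubling}), $\tilde\mu$ is Ahlfors $p$-regular for $d$.

Suppose that $d'$ is quasisymmetric to $d_0$ and carries a $p'$-regular measure $\mu'$, with $p'<p$. Fix $z_0$ and put $f(z)=\int d'(\sigma_az,\sigma_az_0)\,da$, a nonconstant continuous function. For $B=B(z,2^{-n})\in\B_n$, Jensen's inequality and quasisymmetry give
$$
(\osc_Bf)^p\leq\int(\diam_{d'}\sigma_aB)^p\,da\leq o(1)\int\mu'\bigl(B_{d_0}(\sigma_az,2^{-n})\bigr)\,da,
$$
uniformly as $n\to\infty$. By (\ref{eq_visual}), a given point lies in the last ball only for a set of $a$ of measure $\lesssim1/\om(B)$, and only if it projects into a fixed multiple of $B$. Hence $S_n(f)\to0$. This contradicts $S_n(f)\gtrsim a_n\gtrsim1$.
\end{proof}

Corollary \ref{cor_sector}(2) and Lemma \ref{lem_regular} give $|p-\log_2k|\leq C$, which completes part (1). Part (2) now follows from a theorem of Bonk and Kleiner \cite[Thm.~1.3 and the paragraph after it]{BoK}: if a compact Ahlfors $p$-regular space, $p>1$, is quasisymmetric to the boundary of a hyperbolic group and has Ahlfors regular conformal dimension $p$, then it is $p$-Loewner.

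\section{The analytic dimension}\label{sec_analytic}

By part (2), $(\D G,d,\tilde\mu)$ is quasiconvex \cite{HK} and has a measurable differentiable structure, whose charts have dimension at least $1$ \cite{Ch}. We use the following result \cite[Thm.~1.11 of the arXiv version]{CKS}. At almost every point of a doubling differentiability space, and for every unit tangent vector there, each tangent cone contains a geodesic line along which the limit of the coordinate map moves with that velocity.

The function $f=u\circ\Pi$ is $d$-Lipschitz, by (\ref{eq_metric}). Suppose that some chart of the differentiable structure has positive measure and dimension at least $2$. At a typical point of it, apply the result to a unit vector in the kernel of $df$. By quasiconvexity, we obtain curves $\gamma_n\subset\D G$ with $d$-diameters $r_n\to0$, lengths $\lesssim r_n$, and $\osc_{\gamma_n}f=o(r_n)$.

Let $K_n=\Pi\gamma_n$. As in the proof of (\ref{eq_metric}), $\rho(B_{K_n})\approx r_n$. For any $N$ and large $n$, Proposition \ref{prop_long} gives disjoint balls $B_i$ centered on $K_n$ with $\sum\rho(B_i)\geq N\rho(B_{K_n})$. The curve $\gamma_n$ has disjoint subcurves projecting to paths in $B_i$ from the center to the boundary. By (\ref{eq_metric}), their $d$-diameters are $\gtrsim\rho(B_i)$. So $\gamma_n$ has length $\gtrsim Nr_n$, which is impossible for large $N$. This proves part (4), and with it Theorem \ref{thm_main}. \qed

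\end{document}
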